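# Sharp asymptotics for the stationary measure of the two-dimensional open ASEP: The maximal current phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the open asymmetric simple exclusion process (ASEP) with fixed rates on a two-dimensional cylinder of length $N$. In the maximal current phase, we prove that the stationary density at distance $k$ from a reservoir differs from $1/2$ by an explicit constant times $(\log k)^{2/3}/k$. This confirms a prediction made by Janssen and Oerding in 1996. We also show that the current exceeds its limit by an explicit constant times $(\log N)^{4/3}/N^2$, and we determine the bulk profile and the crossover at the triple point. As an application, we find the exact height at which horizontal bands stop being close to Bernoulli in total variation. The proofs combine a local entropy balance with a multiscale corrector and do not use integrability.

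## 1. Introduction and main results

### 1.1. Preface

When a driven lattice gas is placed between two reservoirs, the reservoirs select the phase of the bulk. Liggett [15] found this for the one-dimensional ASEP, and Krug [12] proposed it as a general principle. In the maximal current phase, the bulk density is $1/2$ and the influence of the reservoirs decays only algebraically.

In one dimension, this decay is of order $k^{-1/2}$ at distance $k$ from the boundary [6, 19]. Schmid and Yang [20, 21] recently gave quantitative total variation approximations of the stationary measure itself. These results rest on exact representations of the measure, and no such representation is known in two dimensions.

Dimension two is also the critical dimension for driven diffusive systems. Using a renormalization group calculation for a continuum model, Janssen and Oerding [10] predicted that the decay there is of order $(\log k)^{2/3}/k$. We prove this for the ASEP, identify the constant, and determine the stationary current and profile throughout the maximal current phase.

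### 1.2. The open ASEP on a cylinder

Fix $q\in[0,1)$ and $\kappa>0$. Configurations are $\tau\in\{0,1\}^{\{1,\dots,N\}\times\mathbb Z_M}$. Particles jump to vacant neighbouring sites at rate $1$ to the right, $q$ to the left, and $\kappa$ in each vertical direction.

At each site of column $1$, particles enter at rate $\rho_{\rm L}$ and exit at rate $q(1-\rho_{\rm L})$. At each site of column $N$, they enter at rate $q\rho_{\rm R}$ and exit at rate $1-\rho_{\rm R}$. This is Liggett's condition on the boundary rates, as in [20].

For $\rho_{\rm L}>0$ and $\rho_{\rm R}<1$ the chain is irreducible. We write $\mu$ for its stationary measure, $\rho_k$ for the density in column $k$, and $J$ for the mean current through one horizontal bond. Set
$$D(L)=\Big(\frac{3(1-q)^2}{16\pi\sqrt\kappa}\log L\Big)^{2/3}.$$

### 1.3. Statement of the main results

**Theorem 1.1.** *Fix $\rho_{\rm L}>\frac12>\rho_{\rm R}$, and let $N\to\infty$ with $\liminf M/N>0$. Then*
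$$J=\frac{1-q}4+\big(\pi^2+o(1)\big)\frac{D(N)^2}{(1-q)N^2},\qquad \rho_k=\frac12+\Big(\pi\cot\frac{\pi k}N+o(1)\Big)\frac{D(N)}{(1-q)N},$$
*uniformly for $k/N$ in compact subsets of $(0,1)$.*

The next result is the law predicted in [10].

**Theorem 1.2.** *Fix $\rho_{\rm L}>\frac12\ge\rho_{\rm R}$. If $k\to\infty$, $k/N\to0$ and $M\ge k$, then*
$$\rho_k=\frac12+\big(1+o(1)\big)\frac{D(k)}{(1-q)k}.$$

There is no upper bound on $N$ or $M$ in terms of $k$. Hence the same asymptotics hold for every measure on the half-plane obtained as a limit point of $\mu$ when $N,M\to\infty$.

Theorem 1.1 is the case $A=B=\infty$ of the following result, which also covers the phase boundaries and the triple point.

**Theorem 1.3.** *Let $N\to\infty$ with $\liminf M/N>0$. Let $\rho_{\rm L}\ge\frac12\ge\rho_{\rm R}$ depend on $N$ in such a way that*
$$\frac{(1-q)N}{D(N)}\Big(\rho_{\rm L}-\frac12\Big)\to A\in[0,\infty],\qquad \frac{(1-q)N}{D(N)}\Big(\frac12-\rho_{\rm R}\Big)\to B\in[0,\infty],$$
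*with $A+B>0$. Let $\omega\in(0,\pi]$ solve $\omega=\arctan(A/\omega)+\arctan(B/\omega)$. Then*
$$\frac{(1-q)N^2}{D(N)^2}\Big(J-\frac{1-q}4\Big)\to\omega^2,\qquad \frac{(1-q)N}{D(N)}\Big(\rho_{\lfloor yN\rfloor}-\frac12\Big)\to\omega\tan\big(\arctan(A/\omega)-\omega y\big),$$
*locally uniformly in $y\in(0,1)$.*

### 1.4. Approximation of the stationary measure

**Theorem 1.4.** *In the setting of Theorem 1.1, fix $\varepsilon\in(0,\frac12)$, and let $\mathcal B_N$ be a set of sites in the columns $[\varepsilon N,(1-\varepsilon)N]$.*

*(i) If $\mathcal B_N$ has $O(N/D(N)^2)$ sites in each column, then*
$$\Big\|\mu|_{\mathcal B_N}-\bigotimes_{x\in\mathcal B_N}\mathrm{Ber}(\rho_{x_1})\Big\|_{\rm TV}\to0 .$$

*(ii) If $\mathcal B_N$ consists of the first $m_N$ rows of these columns and $m_ND(N)^2/N\to t\in[0,\infty]$, then*
$$\big\|\mu|_{\mathcal B_N}-\mathrm{Ber}_{\mathcal B_N}(\tfrac12)\big\|_{\rm TV}\to\operatorname{erf}\Bigg(\frac{\pi}{1-q}\sqrt{\frac t2\int_\varepsilon^{1-\varepsilon}\cot^2(\pi y)\,dy}\Bigg).$$

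Thus such a band is asymptotically $\mathrm{Ber}(\frac12)$ if and only if its height is $o(N/(\log N)^{4/3})$.

### 1.5. Related work

Van Beijeren, Kutner and Spohn [2] predicted that the diffusivity of the two-dimensional ASEP grows like $(\log t)^{2/3}$. Divergence was proved in [13], and Yau [22] obtained the exponent. Sharp asymptotics are due to Cannizzaro, Moulard and Toninelli [4] for the stochastic Burgers equation, and to Moulard [17] for the ASEP. Our $D(L)$ is asymptotic to half of the diffusivity in [17] at density $\frac12$ and time $L^2$. These works concern fluctuations around a known invariant measure, and we do not use their results.

In dimensions $d\ge3$, Esposito, Marra and Yau [7] derived the viscous Burgers equation for small perturbations of a constant density; see also [14]. Benois, Esposito, Marra and Mourragui [3] treated open boundaries in these dimensions, with reservoir densities within $O(1/N)$ of $\frac12$.

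Several of our tools have precedents. Entropy balances for marginals go back to Holley [9] and Fritz [8]. The use of flows to replace a spin by a block average follows Jara and Menezes [11]. Our corrector is a real-space relative of the resolvent ansatz in [4, 17], organized scale by scale as in the homogenization arguments of [1, 5].

### 1.6. Scope and perspective

We use nearest-neighbour jumps, a drift perpendicular to the reservoirs, and attractiveness. We do not treat the high and low density phases, and we do not identify the fluctuations around the profile. Apart from the basic coupling and standard probabilistic inequalities, the proofs are self-contained.

### 1.7. Overview of the proof ideas

The aim is to justify the Riccati equation
$$J=(1-q)\rho(1-\rho)-D(L)\rho'$$
at distance of order $L$ from the reservoirs. A polynomial corrector gives this equation up to an error controlled by the entropy dissipation.

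The main difficulty is that almost all dissipation takes place next to the reservoirs. The total per row is of order one, whereas we need the bound $D(L)^{3+o(1)}L^{-3}$ at distance $L$. To localize it, we consider the conditional mean $b$ of a spin given the spins downstream. The entropy flux through a column is, to leading order, a negative multiple of $\mathbb Eb^3$.

This sign first gives bounds that are correct up to powers of $\log L$. These suffice to control the corrector. We then apply the corrector to the entropy flux itself and improve the power of the logarithm by iteration. Finally, an exact formula for the total dissipation near the triple point shows that the local density is asymptotically deterministic.

### 1.8. Outline of the paper

Section 2 derives the entropy balance, and Section 3 gives the first bounds on the dissipation. Section 4 constructs the corrector. Section 5 sharpens the dissipation bound, and Section 6 proves the main theorems. Appendix A contains estimates on polynomials under $\mu$.

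## 2. An entropy balance for the stationary measure

In this section, we express the dissipation in terms of conditional means of spins. We write $\lesssim$ for inequalities up to constants depending on $q$, $\kappa$, and the parameters $\varepsilon,\alpha$ introduced in Section 3. For random variables, $\|\cdot\|$ is the norm of $L^2(\mu)$.

### 2.1. Notation and monotonicity

Put $\lambda=(1-q)/2$, $d=(1+q)/2$, $\sigma=2\tau-1$, $u_k=2\rho_k-1$ and $\delta=2J-\lambda$. Let $\nu_\theta$ be the product measure with mean spin $\theta$. We represent the reservoirs by columns $0$ and $N+1$ of independent spins, with means $u_0=2\rho_{\rm L}-1$ and $u_{N+1}=2\rho_{\rm R}-1$.

For a bond $e=(v-\mathsf e_a,v)$, write $\nabla_e\sigma=\nabla_a\sigma_v=\sigma_v-\sigma_{v-\mathsf e_a}$. The column of $e$ is that of $v-\mathsf e_a$. The generator is $\mathcal L=\sum_e\mathcal L_e$. Twice the particle current through $e$ equals
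$$j_e=-d\,\nabla_e\sigma+\lambda(1-\sigma_{v-\mathsf e_1}\sigma_v)\quad(a=1),\qquad j_e=-\kappa\nabla_e\sigma\quad(a=2).$$
Thus, for $x$ in column $k$,
$$\delta=-\lambda\,\mathbb E[\sigma_x\sigma_{x-\mathsf e_1}]-d\,(u_k-u_{k-1}).\tag{2.1}$$

We use the following standard facts. The first two come from the basic coupling; see [16].

- **(M1)** The measure $\mu$ is stochastically increasing in $u_0$ and $u_{N+1}$. It equals $\nu_\theta$ when both are $\theta$.
- **(M2)** The marginal of $\mu$ on the first $N'$ columns dominates the stationary measure with $N'$ columns, the same $\rho_{\rm L}$, and $\rho_{\rm R}=0$.
- **(M3)** Horizontal reflection combined with $\sigma\mapsto-\sigma$ maps the reservoirs $(u_0,u_{N+1})$ to $(-u_{N+1},-u_0)$.

By (M1) and (2.1) at $k=N+1$ and $k=1$, the number $\delta$ is increasing in $u_0$ and decreasing in $u_{N+1}$. In particular, $\delta\ge0$ when $u_0\ge0\ge u_{N+1}$.

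Write $\langle z\rangle=1+|z|$ and $(p\sigma)_x=\sum_zp(z)\sigma_{x+z}$. For $r\ge1$, fix a probability kernel $g_r$ supported in $[-2r,-r]\times[0,r]$, with $g_r\lesssim r^{-2}$ and $|\nabla g_r|\lesssim r^{-3}$. Set $Z^r=g_r\sigma$. A *flow from $p$ to $p'$* is a function $f$ on bonds such that $(p'\sigma)_0-(p\sigma)_0=\sum_ef(e)\nabla_e\sigma$ for all functions $\sigma$.

**Lemma 2.1.** *Let $1\le s\le r$, and let $p\lesssim s^{-2}$ be a probability kernel of range $O(r)$. There is a flow $f$ from $p$ to $g_r$, of range $O(r)$, with*
$$|f(e)|\lesssim\sum_zp(z)\langle e-z\rangle^{-1}\lesssim s^{-1},\qquad \sum_ef(e)^2\lesssim1+\log(r/s).\tag{2.2}$$
*If $p$ is supported in $\{z_1\le-1\}$, then so is $f$. If $p$ is the point mass at $-\mathsf e_1$, then the sum of $|f|$ over any one column is $O(1)$.*

*Proof.* Sample $z\sim p$ and $z'\sim g_r$ independently, and join them by a monotone lattice path within distance $2$ of the segment. Let $f$ be the mean of the unit flow along this path. Given $z$, the path uses $e$ for $O(r^2/\langle e-z\rangle)$ values of $z'$, which gives the first bound. The second follows from
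$$\sum_{|e|\lesssim r}\langle e-z\rangle^{-1}\langle e-w\rangle^{-1}\lesssim1+\log_+(r/\langle z-w\rangle).$$
The last two claims hold for each path. ∎

### 2.2. Dissipation and entropy flux

Let $\pi_k$ be the law of the columns $k,\dots,N$, and let $e$ be a bond within these columns. Given values of the other spins in these columns, let $s$ and $t$ be the $\pi_k$-probabilities of the configurations with $(+,-)$ and $(-,+)$ on $e$. With $\phi(s,t)=s\log(s/t)-s+t$, set
$$I_e^k=\sum\big(\phi(s,t)+q\phi(t,s)\big)\quad(a=1),\qquad I^k_e=\kappa\sum\big(\phi(s,t)+\phi(t,s)\big)\quad(a=2),$$
where the sums run over the values of the other spins. For bonds leading to a reservoir, we include the reservoir column in $\pi_k$.

By joint convexity of $\phi$, the quantity $I_e^k$ is non-increasing in $k$. Let $I_j^k$ be the sum of $I^k_e$ over one horizontal and one vertical bond of column $j$, and put $\mathfrak d_j=I_j^{j-1}$.

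Suppose that $\psi$ depends only on columns $\ge k$, and not on the endpoints of $e$. We have $\phi(s,t)\ge\frac{(s-t)^2}{2(s+t)}$ and $\phi(s,t)+\phi(t,s)\ge\frac{2(s-t)^2}{s+t}$. The Cauchy–Schwarz inequality therefore gives
$$\mathbb E[\psi\nabla_e\sigma]^2\lesssim I_e^k\,\|\psi\|^2,\tag{2.3}$$
$$\kappa\,\mathbb E[\psi\nabla_e\sigma]^2\le\tfrac12 I_e^k\,\mathbb E[\psi^2(\nabla_e\sigma)^2]\qquad\text{if $e$ is vertical}.\tag{2.4}$$

For $x$ in column $k$, let $\mathcal G_x$ be generated by all spins in columns $k,\dots,N$ other than $\sigma_x$. Define
$$b_x=\mathbb E[\sigma_x\mid\mathcal G_x],\qquad \mathsf j_x=\mathbb E[j_{(x-\mathsf e_1,x)}\mid\mathcal G_x].$$
Throughout, expectations indexed by a column $k$ include an average over the sites $x$ of that column, and we then write $b_k$, $\mathsf j_k$, and so on.

**Lemma 2.2.** *Let $F_k=\mathbb E[\mathsf j_k\operatorname{artanh}b_k-\lambda b_k]$. For $2\le k<k'\le N$,*
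$$\sum_{j=k}^{k'-1}I_j^k\le F_k-F_{k'}.\tag{2.5}$$
*If $\theta=u_{N+1}\in(-1,1)$, then for $2\le k\le N$,*
$$I(k):=\sum_{j=k}^NI_j^k=\mathbb E\big[\mathsf j_k(\operatorname{artanh}b_k-\operatorname{artanh}\theta)-\lambda(b_k-\theta)\big].\tag{2.6}$$
*If also $u_0\in(-1,1)$, then*
$$I(0)=(\lambda+\delta)(\operatorname{artanh}u_0-\operatorname{artanh}u_{N+1})-\lambda(u_0-u_{N+1}).\tag{2.7}$$

*Proof.* For a bond within the columns of $\pi_k$, the identity $s\log(t/s)=t-s-\phi(s,t)$ gives
$$\mathbb E[\mathcal L_e\log\pi_k]=-I_e^k+\lambda\mathbf 1_{\{a=1\}}\mathbb E\nabla_e\sigma .$$
For $e=(x-\mathsf e_1,x)$ with $x$ in column $k$, raising $\sigma_x$ changes $\log\pi_k$ by $2\operatorname{artanh}b_x$. Hence $\mathbb E[\mathcal L_e\log\pi_k]=\mathbb E[\mathsf j_x\operatorname{artanh}b_x]$.

Now use $\mathbb E[\mathcal L\log(\pi_k/\pi_{k'})]=0$. A transition affecting only columns $\ge k'$ contributes a non-positive multiple of a relative entropy between two conditional laws of the columns $k,\dots,k'-1$. Dropping these terms gives (2.5).

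For (2.6), include column $N+1$ in $\pi_k$. Its factor contributes $(\lambda+\delta)\operatorname{artanh}\theta$ per row to $\sum_e\mathbb E[\mathcal L_e\log\pi_k]$, while the remaining factor contributes zero by stationarity. Since $\mathbb E\mathsf j_k=\lambda+\delta$, we get (2.6). Including both reservoir columns gives (2.7). ∎

### 2.3. Estimates on the conditional means

Identify $\mathbb Z_M$ with $\{1,\dots,M\}$. Let $\mathcal F_x\subset\mathcal G_x$ be generated by the spins at sites lexicographically larger than $x$, and put $\beta_x=\mathbb E[\sigma_x\mid\mathcal F_x]$. The variables $\sigma_x-\beta_x$ are martingale differences, and $\beta_x$ is below $b_x$ in the convex order.

With $y=x-\mathsf e_1$, we have $\mathcal G_x\subset\mathcal F_y$. We define $\mathsf v_x$ and $\Xi_x$ by
$$\mathsf v_x=\operatorname{Var}(\beta_y\mid\mathcal G_x),\qquad \mathsf j_x=\lambda(1-b_x^2-\mathsf v_x)+\Xi_x .$$

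**Lemma 2.3.** *Let $2\le R\le M/10$, let $W$ be an interval of columns, and let $W^-$ be $W$ extended by $4R$ columns to the left, with $\min W^-\ge3$. Let $\theta\in[0,\frac14]$ and $\bar b=b-\theta$.*

*(i) For $1\le r\le R$ and $\mathcal H_x\in\{\mathcal F_x,\mathcal G_x\}$,*
$$\sum_W\big\|\mathbb E[Z^r_x-\sigma_x\mid\mathcal H_x]\big\|^2\lesssim r^2\sum_{W^-}\mathfrak d .$$

*(ii) For kernels $p_x$ supported in $[-3R,-1]\times[-3R,3R]$,*
$$\sum_W\big\|\operatorname{Cov}(\sigma_x,(p_x\sigma)_x\mid\mathcal F_x)\big\|^2\le\sup_x\|p_x\|_{\ell^2}^2\sum_{W^-}\mathbb E\bar b^2 .$$

*(iii) For $X=Z^s_x$ with $s\le R$, or $X=\sigma_{x-\mathsf e_1}$ with $s=1$,*
$$\sum_W\big\|\operatorname{Cov}(\sigma_x,X\mid\mathcal F_x)\big\|^2\lesssim\big(1+\log(R/s)\big)\sum_{W^-}\mathfrak d+R^{-2}\sum_{W^-}\mathbb E\bar b^2 .$$

*(iv) We have $\Xi_x=-\lambda\mathbb E[\sigma_y\sigma_{y-\mathsf e_1}-\beta_y^2\mid\mathcal G_x]+\Xi'_x$ with $\|\Xi'_k\|^2\lesssim\mathfrak d_{k-1}+\mathfrak d_{k-2}$. Moreover,*
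$$\sum_W\mathbb E\,\Xi^2\lesssim\log R\sum_{W^-}\mathfrak d+R^{-2}\sum_{W^-}\mathbb E\bar b^2 .$$

*(v) For $t\in(0,1)$, any function $r:[t,2]\to[1,R]$ and either sign,*
$$\sum_W\mathbb E\big[|\bar b|^3;\ \pm\bar b>2t\big]\lesssim\int_t^2r(s)^2ds\sum_{W^-}\mathfrak d+\int_t^2s\sum_W\mathbb E\big(\pm(Z^{r(s)}-\theta)-s/2\big)_+ds .$$

*Proof.* For (i), write $Z^r_x-\sigma_x$ using the bond $(y,x)$ followed by the flow of Lemma 2.1. By (2.3), the norm of the conditional expectation is at most a constant times $\sum_{k-2r\le j<k}\sqrt{\mathfrak d_j}$. Square and sum over $k$.

For (ii), let $\Delta_xX=\mathbb E[X\mid\mathcal F_x,\sigma_x]-\mathbb E[X\mid\mathcal F_x]$. Then $\|\operatorname{Cov}(\sigma_x,X\mid\mathcal F_x)\|\le\|\Delta_xX\|$. By orthogonality of martingale increments, $\sum_{x:\,x_1>w_1}\|\Delta_x\sigma_w\|^2\le\mathbb E\bar b_w^2$. Apply the Cauchy–Schwarz inequality to the sum defining $(p_x\sigma)_x$ and sum over $x$.

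For (iii), write $X=Z^R_x-\sum_ef(e-x)\nabla_e\sigma$. The first term is covered by (ii). For the second, orthogonality and (2.3) show that the sum of $\|\Delta_x\nabla_e\sigma\|^2$ over all $x$ strictly to the right of $e$ is at most $C\mathfrak d_j$, where $j$ is the column of $e$. Conclude by the Cauchy–Schwarz inequality and (2.2).

For (iv), put $b'=\mathbb E[\sigma_y\mid\mathcal G_x]$. Then
$$\Xi_x=d(b'-b_x)+\lambda(b_x^2-b'^2)-\lambda\mathbb E[\sigma_y\sigma_x-\beta_y^2\mid\mathcal G_x].$$
Since $\sigma_y\sigma_x-\sigma_y\sigma_{y-\mathsf e_1}=\sigma_x\nabla_1\sigma_y+\sigma_{y-\mathsf e_1}\nabla_1\sigma_x$, the first claim follows from (2.3). The second follows from (iii), (2.3) and
$$\mathbb E[\sigma_yX\mid\mathcal F_y]-\beta_y^2=\beta_y\,\mathbb E[X-\sigma_y\mid\mathcal F_y]+\operatorname{Cov}(\sigma_y,X\mid\mathcal F_y).\tag{2.8}$$

For (v), Markov's and Jensen's inequalities give
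$$\mathbb P(\pm\bar b_x>s)\le16s^{-2}\big\|\mathbb E[Z^r_x-\sigma_x\mid\mathcal G_x]\big\|^2+4s^{-1}\mathbb E\big(\pm(Z^r_x-\theta)-s/2\big)_+ .$$
Take $r=r(s)$, multiply by $s^2$, integrate, and use (i). ∎

**Lemma 2.4.** *If $u_{N+1}=\theta\in[0,\frac14]$ and $\bar b=b_k-\theta$, then for $2\le k\le N$,*
$$I(k)+c\,\mathbb E\big[\theta\bar b^2+|\bar b|^3\big]\le\frac{\mathbb E[\bar b\,\Xi_k]}{1-\theta^2}+C\,\mathbb E\big[\bar b_-^3+\bar b_-\mathsf v_k+\Xi_k^2\big].\tag{2.9}$$
*For arbitrary reservoirs and $2\le k<k'\le N$,*
$$\sum_{j=k}^{k'-2}I^k_j\le\mathbb E[b_k\Xi_k]-\mathbb E[b_{k'}\Xi_{k'}]+C\sum_{j\in\{k-1,k,k'-1,k'\}}\mathbb E|b_j|^3.\tag{2.10}$$

*Proof.* Let $g(b)=\operatorname{artanh}b-\operatorname{artanh}\theta$. The integrand in (2.6) equals $\lambda Q(b)-\lambda\mathsf v g(b)+\Xi g(b)$, where
$$Q(b)=(1-b^2)g(b)-\bar b=-2\int_\theta^bs\,g(s)\,ds\le-\theta\bar b^2-\tfrac23|\bar b|^3+C\bar b_-^3 .$$
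We check (2.9) pointwise. Since $-q(1+b)\le\mathsf j\le1-b$, the integrand is bounded above. It is at most $-\lambda/2$ for $b>b_0$, if $b_0$ is close enough to $1$. This settles the case $|b|>b_0$, with $c$ small and $C$ large. For $|b|\le b_0$, use $g(b)=\bar b/(1-\theta^2)+O(\theta\bar b^2+|\bar b|^3)$ and Young's inequality.

For (2.10), start from (2.5). On $\{|b|\le\frac12\}$, the integrand of $F$ is $b\Xi+O(|b|^3+|b|\mathsf v)$. On $\{|b|>\frac12\}$ it is bounded above, which suffices for $F_k$.

For $F_{k'}$ we need a lower bound on this event. Let $s,t$ be the conditional probabilities of $(+,-)$ and $(-,+)$ on $(y,x)$ given $\mathcal G_x$, so that $\mathsf j=2(s-qt)$. If $b<-\frac12$, then
$$-\mathsf j\operatorname{artanh}b\le s\log(1/t)\le\phi(s,t)+C .$$
If $b>\frac12$, we get the bound $q\phi(t,s)+C$ in the same way. By convexity, $\mathbb E[\phi(s,t)+q\phi(t,s)]\le I^k_{k'-1}$, which cancels the last term on the left of (2.5). Finally, $\mathbb E[|b_k|\mathsf v_k]\le\mathbb E|b_k|^3+\mathbb E|b_{k-1}|^3$. ∎

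## 3. Bounds on the dissipation away from the reservoirs

From now on, $L$ is a large length scale and $D=D(L)$. For fixed $\varepsilon>0$, an *$\varepsilon$-window* is an interval of at most $L/\varepsilon$ columns at distance at least $\varepsilon L$ from both reservoirs. Unless stated otherwise, we assume $u_0\ge0\ge u_{N+1}$ and $M\ge\varepsilon L$.

We write $\operatorname{Av}f\lesssim x$ if, for every $\varepsilon$, we have $\sum_W|f_k|\le C_\varepsilon Lx$ for all large $L$, all $\varepsilon$-windows $W$, and all such parameters. Put
$$h=\lfloor L/(\log L)^{1/8}\rfloor,\qquad \iota_j=I_j^{j-h}\ge\mathfrak d_j .$$

**Proposition 3.1.** *For every $\alpha>3$,*
$$\operatorname{Av}\iota\lesssim D^\alpha L^{-4}\qquad\text{and}\qquad\operatorname{Av}\mathbb E|b|^3\lesssim D^\alpha L^{-3}.\tag{3.1}$$

The proof is completed in Section 5. Here we establish (3.1) for $\alpha=36$. We set $\theta=(\log L)^8/L$ and $\mathsf a=(\log L)^2$.

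**Lemma 3.2.** *Given at most $L^3$ sites in an $\varepsilon$-window, there is a coupling of $\sigma\sim\mu$ with $\zeta^\pm\sim\nu_{\pm\theta}$ under which $\zeta^-\le\sigma\le\zeta^+$ on these sites with probability at least $1-\exp(-(\log L)^3)$.*

*Proof.* By (M1), the system with reservoirs $(1,\theta)$ dominates both $\mu$ and $\nu_\theta$. By (M3) and a union bound, it suffices to show that in this system
$$\mathbb E(b_{k_0}-\theta)^2\le\exp(-c(\log L)^4)\qquad\text{for }k_0\ge\varepsilon L.\tag{3.2}$$

Let $t=c_0\theta$, $R=\mathsf a/t$ and $\Lambda=C_0\mathsf a^2/t$. We sum (2.9) over $5R\le k\le N$ with weights $w_k=e^{-|k-k_0|/\Lambda}$. The weights vary by a bounded factor over distances $O(R)$, so Lemma 2.3 applies to the weighted sums. Since (2.9) gives $\mathfrak d_j\le I(j-1)\le C$, the columns below $6R$ contribute at most $\exp(-c(\log L)^4)$.

Apply Lemma 2.3(v) with the minus sign and $r(s)=\mathsf a/s$. The system dominates $\nu_\theta$, so Hoeffding's inequality bounds the expectation on its right side by $Ce^{-c\mathsf a^2}$. Thus
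$$\sum w\,\mathbb E\bar b_-^3\lesssim t\sum w\,\mathbb E\bar b^2+\frac{\mathsf a^2}t\sum w\,\mathfrak d+e^{-c(\log L)^4}.$$
The same bound holds for $\sum w\,\mathbb E[|\bar b\Xi|+\Xi^2]$, by $|\bar b\Xi|\le t\bar b^2+\Xi^2/t$ and Lemma 2.3(iv). Moreover, $\mathbb E[\bar b_-\mathsf v_k]\le\eta\,\mathbb E|\bar b_{k-1}|^3+C_\eta\mathbb E\bar b_-^3$ for every $\eta>0$. Choosing first $\eta$ and then $c_0$ small, we obtain
$$\sum w\Big(I+\frac c2\theta\,\mathbb E\bar b^2\Big)\le C\frac{\mathsf a^2}{t}\sum w\,\mathfrak d+e^{-c(\log L)^4}.$$

Finally, $\mathfrak d_j\le I(j-1)-I(j+1)$. Summation by parts gives $\sum w\mathfrak d\le C\Lambda^{-1}\sum wI+e^{-c(\log L)^4}$. For $C_0$ large, this term is absorbed on the left, and (3.2) follows. ∎

**Lemma 3.3.** *The bounds (3.1) hold for $\alpha=36$.*

*Proof.* Apply Lemma 2.3 with $\bar b=b$, $t=4\theta$, $R=\mathsf a/t$ and $r(s)=\mathsf a/s$. Lemma 3.2 controls the tails of $Z^{r(s)}$ for both signs. Using $|b\Xi|\le\theta b^2+\Xi^2/\theta$, we find that for windows $W$ of length at least $R$,
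$$\sum_W\mathbb E\big[|b|^3+|b\Xi|\big]\lesssim|W|\theta^3+\frac{\mathsf a^2}\theta\sum_{(W^-)^-}\mathfrak d.\tag{3.3}$$

Average (2.10) over $k$ and $k'$ in intervals of length $\Lambda=C_0\mathsf a^2/\theta$ on either side of a window $W$. For large $C_0$, this gives
$$\sum_W\mathfrak d\le C\theta^3+\tfrac12\sum_{W'}\mathfrak d,$$
where $W'$ is $W$ enlarged by $2\Lambda$ on both sides. Every such sum is $O(1)$ by (2.10), and $\Lambda\log L=o(L)$. After $\lceil5\log L\rceil$ iterations, we get $\sum_W\mathfrak d\lesssim\theta^3$.

Now (3.3) gives $\operatorname{Av}\mathbb E[|b|^3+|b\Xi|]\lesssim\theta^3$. Averaging (2.10) over intervals of length of order $L$, at distance at least $h$ from $W$, gives $\sum_W\iota\lesssim\theta^3$. It remains to note that $\theta^3\lesssim D^{36}L^{-3}$. ∎

## 4. Fick's law with a diverging coefficient

The goal of this section is to replace the nonlinear part of the current by a gradient. Put
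$$n=\lceil(\log\log L)^2\rceil,\qquad\gamma=(\log\log L)^5 .$$
We write $K$ for any quantity bounded by $\exp(C(\log\log L)^4)$. We write $\mathfrak n$ for any quantity which is $O(e^{-c\gamma})$ for some $c>0$, and call it *negligible*. Note that $K\mathfrak n$ is negligible.

Let $R=L/D^{\alpha/4}$ with $\alpha\in[3,36]$. Write $Z=Z^R$, and let $\tilde Z_x=\sum_zg_R(z)\sigma_{x-\mathsf e_1-z}$ be the reflected block average, which lies to the right of $x$. Let $S_x$ be one of $1$, $L(\tilde Z_x+Z_x)$ and $L(\tilde Z_x-Z_x)$.

**Proposition 4.1.** *There are $D_*=(1+o(1))D$ and $\ell\le e^{-\gamma}L$, with $\log(L/\ell)\le D^{4/5}$, such that the following holds. Let $G$ be a function of the column, supported in an $\varepsilon$-window, with $|G|\le1$ and $|\nabla G|\le K/L$. Let $W$ be this window enlarged by $h$ on both sides. Then*
$$\Big|\sum_kG_k\,\mathbb E\Big[S_x\big(\lambda\sigma_x\sigma_{x-\mathsf e_1}-\lambda\sigma_xZ_x^\ell-(D_*-d)\nabla_1\sigma_x\big)\Big]\Big|\lesssim D^{2/5}\sum_W\|S\|\sqrt\iota+\frac{\mathfrak n}L,\tag{4.1}$$
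$$\Big|\sum_kG_k\,\mathbb E\big[S_x\sigma_x(\sigma_{x-\mathsf e_1}-Z_x^\ell)\big]\Big|\lesssim\sqrt{\log L}\sum_W\|S\|\sqrt\iota+\frac{\mathfrak n}L,\tag{4.2}$$
$$D\,\Big|\sum_kG_k(u_k-u_{k-1})\Big|\le(1+o(1))\sqrt D\sum_k|G_k|\sqrt{\iota_k}+CD^{2/5}\sum_W\sqrt\iota+\frac{\mathfrak n}L.\tag{4.3}$$

### 4.1. Polynomials under the stationary measure

The polynomial with kernel $p$ is $\sum p(y)\sigma_{y_1}\cdots\sigma_{y_m}$, summed over distinct sites. We write ${:}\,\cdots{:}$ for a product which is expanded and from which all terms with a repeated site are deleted. Here a factor $\nabla_e\sigma$ is regarded as occupying both endpoints of $e$.

For a tuple $y$ of sites, let
$$T(y)=\sum_{\text{trees}}\ \prod_{\{i,j\}\in\text{tree}}\langle y_i-y_j\rangle^{-1},$$
where the sum runs over trees on the index set. Define $T'(y)$ in the same way, but summing over trees with one marked edge, whose factor is squared.

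A polynomial has *size $B$ at $v$* if in each degree it has a kernel bounded by $B\,T(v,y)$. It is *local* if it only involves sites within distance $K\ell$ of $v$. All polynomials below have degree at most $n+3$ and are supported in a window. Their monomials, together with $v$, have diameter $o(h)$.

We write $P\approx P'$ if $|\mathbb E[P-P']|\le\mathfrak nM/L$. The next three lemmas follow from Lemmas 3.2 and 3.3. Their proofs are deferred to Appendix A.

**Lemma 4.2.** *If $P$ has size $K$ at $v$, then $\|P\|_4\le K$. Moreover, for each box of side $h$ in a window, there is a coupling with $\zeta\sim\nu_0$ such that $\|P(\sigma)-P(\zeta)\|_4=\mathfrak n$ for all local $P$ of size $K$ supported in that box.*

**Lemma 4.3.** *If $P$ has degree at least two and its kernel is bounded by $\mathfrak nT'$, then $P\approx0$.*

**Lemma 4.4.** *Let $e$ be a bond of column $j$ with endpoint $v$, and let $\varphi$ be local and of size $K$ at $v$. Then*
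$$\big|\mathbb E\,{:}\nabla_e\sigma\,S_v\varphi{:}\big|\lesssim\sqrt{\iota_j}\,\big(\|\varphi\|_{L^2(\nu_0)}\|S_j\|+\mathfrak n\big).$$

By (2.3) and Lemmas 3.3 and 4.2, we also have
$$\sum_e{:}\nabla_e\sigma\,\psi_e{:}\ \approx0\qquad\text{if each $\psi_e$ has negligible size at $e$.}\tag{4.4}$$

### 4.2. The scales

Let $r_j=e^{\gamma j^2}$ and $r_j^+=e^{-\gamma}r_{j+1}$, so that $\log(r_j^+/r_j)=2\gamma j$. Let $j_*$ be maximal with $r_{j_*+2}\le e^{-\gamma}L$, and put $\ell=r_{j_*+2}$. Then $\gamma j_*^2\sim\log L$ and $\log(L/\ell)\lesssim\gamma j_*=o(D^{4/5})$. Define
$$D_1=d,\qquad D_{j+1}=D_j+\frac{\lambda^2\gamma j}{\pi\sqrt{\kappa D_j}},\qquad D_*=D_{j_*+1},\qquad\eta_j=\frac{D_{j+1}-D_j}{D_j}.$$

The increment $D_{j+1}^{3/2}-D_j^{3/2}$ lies between $3\lambda^2\gamma j/(2\pi\sqrt\kappa)$ and $1+\eta_j$ times this number. The lower bound gives $\eta_j\le\frac4{3(j-1)}$ for $j\ge2$, and clearly $\eta_1\lesssim\gamma$. Summing the increments yields $D_*\sim D$.

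Fix a smooth function $\chi$ which vanishes on $[0,1]$, such that $t\chi'(t)$ is non-decreasing and equals $1$ for $t\ge2$. With $|z|_j^2=z_1^2/D_j+z_2^2/\kappa$, set
$$\Gamma_j(z)=\frac{\lambda}{2\pi\sqrt{\kappa D_j}}\Big(\chi(|z|_j/r_j)-\chi(|z|_j/r_j^+)-2\gamma j\Big),\qquad1\le j\le j_* .$$
This even function has range $Kr_j^+$ and is constant for $|z|\le cr_j$. For $k\le3$, its $k$-th derivatives are bounded by $K(r_j+|z|)^{-k}$. The gradients $\nabla\Gamma_j$ have disjoint supports, and
$$-\lambda\Gamma_j(\mathsf e_1)=D_{j+1}-D_j.\tag{4.5}$$

Integrating in polar coordinates adapted to $|\cdot|_j$ gives
$$\max\big(D_j\|\nabla_1\Gamma_j\|_{\ell^2}^2,\ \kappa\|\nabla_2\Gamma_j\|_{\ell^2}^2\big)\le\tfrac12(D_{j+1}-D_j)+\mathfrak n .$$
Thus $\xi_j:=\|\nabla_1\Gamma_j\|_{\ell^2}^2\le\eta_j/2+\mathfrak n$. Since $(1+\eta/2)^2\le(1+\eta)(1+\eta^2)$, we get for $i\ge1$ that
$$\prod_{j>i}(1+\xi_j)\lesssim(j_*/i)^{2/3},\qquad\prod_{j>i}(1+\xi_j)\le\Big(1+\frac Ci\Big)\sqrt{D_*/D_{i+1}}.\tag{4.6}$$
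In particular, as $D_i=o(D)$ for each fixed $i$,
$$\kappa\sum_i\|\nabla_2\Gamma_i\|_{\ell^2}^2\prod_{j>i}(1+\xi_j)\le\sqrt{D_*}\sum_i\Big(1+\frac Ci\Big)\big(\sqrt{D_{i+1}}-\sqrt{D_i}\big)+\mathfrak n=(1+o(1))D.\tag{4.7}$$

We next define the flows. In the continuum, $\lambda^{-1}(D_j\partial_1^2+\kappa\partial_2^2)\Gamma_j$ is the difference of two smooth probability densities, at the radii $r_j$ and $r_j^+$. Let $p_j$ and $p_j^+$ be their normalized restrictions to $\mathbb Z^2$. By Taylor's formula,
$$f_j=\lambda^{-1}(D_j\nabla_1\Gamma_j,\ \kappa\nabla_2\Gamma_j)$$
is a flow from $p_j$ to $p_j^+$, up to an error kernel bounded by $\mathfrak n\langle z\rangle^{-2}$. Let $p_0^+$ be the point mass at $-\mathsf e_1$.

Join $p_{j-1}^+$ to $p_j$ by connecting both to $g_{r_j\log L}$ with Lemma 2.1. This flow has energy $O(\gamma)$ and range $Kr_j$, and it is bounded by $K/(r_{j-1}^++|e|)$. Hence the inner products between such flows for different $j$ are negligible.

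Let $f^{(i)}$ be the sum of these flows over $j<i$ and of the flow from $p_{i-1}^+$ to $g_{r_{i+1}}$. Then $f^{(i)}+\sum_{j<i}f_j$ is a flow from $p_0^+$ to $g_{r_{i+1}}$, up to the error kernels above, and
$$\|f^{(i)}\|_{\ell^2}^2\lesssim\gamma i,\qquad1\le i\le j_*+1.\tag{4.8}$$
All these flows are bounded by $K/\langle e\rangle$. They are negligible on the bonds touching the origin, since the flow out of $p_0^+$ avoids these bonds.

### 4.3. Two identities

For $c\subset\{1,\dots,j_*\}$ with $|c|\le n$, write $i=i(c)=\min c$, with $i(\emptyset)=j_*+1$. Let $c^-=c\setminus\{i\}$, and let $cj=c\cup\{j\}$ for $j<i$. Define
$$X_j^a(x)=\sum_z\nabla_a\Gamma_j(x-z)\sigma_z,\qquad Y_c(x)=G_xS_x\prod_{j\in c}X_j^1(x),$$
$$H_c=\sum_x{:}\nabla_1\sigma_x\,Y_c(x){:},\qquad V_c=\sum_x{:}\nabla_2\sigma_x\,X_i^2(x)Y_{c^-}(x){:},\qquad Q_c=\sum_x{:}\sigma_x\sigma_{x-\mathsf e_1}Y_c(x){:}.$$
The superscript of $X$ is a direction, and $V_c$ is defined only for $c\neq\emptyset$. For $c\ne\emptyset$, set
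$$\Theta_c=D_iH_c+\kappa V_c+(D_{i+1}-D_i)H_{c^-}.$$

**Lemma 4.5.** *For $c\neq\emptyset$, we have $\Theta_c\approx(D_i-d)H_c-\lambda Q_c$.*

*Proof.* **Step 1.** We first rewrite the generator. Let $\Phi$ be a polynomial supported away from the reservoirs. For $e=(v-\mathsf e_a,v)$, write
$$\Phi=\Phi_0+\sigma_v\Phi_++\sigma_{v-\mathsf e_a}\Phi_-+\sigma_v\sigma_{v-\mathsf e_a}\partial_e^2\Phi,$$
with coefficients not involving the endpoints of $e$. Put $\partial_e\Phi=\Phi_+-\Phi_-$. Then $\mathcal L_e\Phi=j_e\partial_e\Phi$.

Telescoping $\partial\Phi/\partial\sigma_v$ along rows gives $\sum\partial_e\Phi=\sum\nabla_e\sigma\,\partial_e^2\Phi$, with both sums over horizontal bonds. Therefore
$$\mathcal L\Phi=\sum_{e\text{ horizontal}}\Big(\nabla_e\sigma\,(\lambda\partial_e^2\Phi-d\,\partial_e\Phi)-\lambda\sigma_v\sigma_{v-\mathsf e_1}\partial_e\Phi\Big)-\kappa\sum_{e\text{ vertical}}\nabla_e\sigma\,\partial_e\Phi.\tag{4.9}$$

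**Step 2.** Take $\Phi=\frac12\sum_{x,y}\Gamma_i(x-y)\,{:}\sigma_x\sigma_yY_{c^-}(x){:}$. We claim that, up to polynomials of negligible size at $v$,
$$\partial_e\Phi={:}X_i^a(v)Y_{c^-}(v){:},\qquad\partial_e^2\Phi=\Gamma_i(\mathsf e_1)\,{:}Y_{c^-}(v){:},\tag{4.10}$$
where the endpoints of $e$ are excluded from all sums.

Put $r=r_{i+1}$. Call the kernels of the linear factors of $Y_{c^-}$ *slow*. Each slow kernel $p$ satisfies $|p(z)|\le K/(r+|z|)$ and $|\nabla p(z)|\le K/(r+|z|)^2$, and we have $|\nabla G|\le K/r$. On the other hand, $\Gamma_i$ has range $\mathfrak nr$, and $|\Gamma_i(z)|\le\mathfrak nr/\langle z\rangle$.

The kernel of $\partial_e\Phi$ is obtained by taking the difference across $e$ in one variable. If the difference falls on $\Gamma_i$ through $x$, we get half of the claimed term. If it falls on $\Gamma_i$ through $y$, we get the other half after replacing $Y_{c^-}(x)$ by $Y_{c^-}(v)$. This replacement costs a negligible size, because $|x-v|\le\mathfrak nr$. In all other terms, the difference falls on $G$ or on a slow kernel. This gives an extra factor $K/r$, so these terms have negligible size.

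The kernel of $\partial_e^2\Phi$ is obtained by placing two variables at the endpoints of $e$. The pair $\{x,y\}$ gives the claimed term, up to a difference of $Y_{c^-}$ across $e$. For any other pair, one slow kernel is not needed to span a tree. We bound it by $K/r$, and the size is again negligible. This proves (4.10).

**Step 3.** Insert (4.10) into (4.9). The errors multiplied by $\nabla_e\sigma$ are removed by (4.4). Those multiplied by $\sigma_v\sigma_{v-\mathsf e_1}$ are removed by Lemma 4.3, with $e$ as the marked edge. Since $\mathbb E\mathcal L\Phi=0$, (4.5) gives
$$0\approx-(D_{i+1}-D_i)H_{c^-}-dH_c-\kappa V_c-\lambda Q_c ,$$
which is the assertion. ∎

Put $f_c=f^{(i)}$ if $|c|<n$. If $|c|=n$, let $f_c$ be the flow from $p_0^+$ to $g_{r_{i+1}}$ given by Lemma 2.1. Define
$$\mathcal R_c=\lambda\sum_{e,x}f_c(e-x)\,{:}\nabla_e\sigma\,\sigma_xY_c(x){:}\;+\;\mathbf 1_{\{|c|=n\}}(D_i-d)H_c .$$

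**Lemma 4.6.** *We have*
$$(D_i-d)H_c-\lambda Q_c+\lambda\mathbf 1_{\{c=\emptyset\}}\sum_xG_xS_x\sigma_xZ_x^\ell\ \approx\ \mathbf 1_{\{|c|<n\}}\sum_{j<i}\Theta_{cj}+\mathcal R_c .$$

*Proof.* In $Q_c$, fix $x$ and the sites used by $Y_c(x)$. We move the remaining variable from $x-\mathsf e_1$ along the flow from $p_0^+$ to $g_{r_{i+1}}$. More precisely, we apply the flow identity to the function which equals $\sigma$ off the fixed sites and vanishes on them. The error kernels are removed by Lemma 4.3. Three kinds of terms remain.

First, a bond touching a fixed site produces a monomial with two adjacent sites, and we mark this pair. The flow at such a bond is negligible. Indeed, the bond either touches $x$ or lies at distance at least $cr_1$ from $x$. Thus Lemma 4.3 removes these terms.

Second, the endpoint of the flow gives $\sum_x{:}\sigma_xZ_x^{r_{i+1}}Y_c(x){:}$. For $c=\emptyset$, this is the sum in the statement. For $c\neq\emptyset$, it is removed by Lemma 4.3, because
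$$g_{r_{i+1}}(w)\,|\nabla_1\Gamma_i(z)|\le K\frac{r_i^+}{r_{i+1}}\langle w\rangle^{-1}\langle z\rangle^{-2}.$$

Third, the other bonds give $-\sum_{e,x}f(e-x)\,{:}\nabla_e\sigma\,\sigma_xY_c(x){:}$, where $f$ is the full flow. The part $f_c$ yields the first term of $\mathcal R_c$. In the part $f_j$ with $j<i$, the range is $\mathfrak nr_i$. By (4.4), we may therefore move the argument of $Y_c$ from $x$ to the endpoint of $e$. This part then contributes $D_jH_{cj}+\kappa V_{cj}$ to $-\lambda Q_c$. We conclude using $D_i-d=\sum_{j<i}(D_{j+1}-D_j)$. ∎

### 4.4. Proof of Proposition 4.1

There are at most $K$ sets $c$, so we may sum the relations above. Put $\mathcal R^{(m)}=\sum_{m\le|c|\le n}\mathcal R_c$. By Lemmas 4.5 and 4.6 and downward induction on $m$,
$$\sum_{|c|=m}\Theta_c\approx\mathcal R^{(m)}\quad(1\le m\le n),\qquad(D_*-d)H_\emptyset-\lambda Q_\emptyset+\lambda\sum_xG_xS_x\sigma_xZ^\ell_x\approx\mathcal R^{(0)}.\tag{4.11}$$

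**Step 1.** We bound $\mathbb E\mathcal R^{(m)}$. The flows have range $K\ell=\mathfrak nL$. By (4.4), we may replace $S_x$ by its value $S_v$ at the endpoint of $e$. Thus $\mathcal R^{(m)}\approx\sum_e{:}\nabla_e\sigma\,S_v\varphi_e{:}$, where $\varphi_e$ is local and of size $K$.

For fixed $x$, the products $\prod_{j\in c}X_j^1(x)$ are orthogonal under $\nu_0$, with squared norms $\xi_c=\prod_{j\in c}\xi_j$. Each monomial of $\varphi_e$ arises from at most $n+1$ values of $x$. Hence
$$\|\varphi_e\|_{L^2(\nu_0)}^2\lesssim n\sum_{|c|<n}\|f^{(i(c))}\|_{\ell^2}^2\,\xi_c+(\log L)^2\sum_{|c|=n}\xi_c .$$
By (4.6), we have $\sum_{|c|=n}\xi_c\le2^{-n}\prod_j(1+\xi_j)^2\le2^{-n}(\log L)^C$, so the second term tends to zero. By (4.6) and (4.8), the first term is at most a constant times
$$n\gamma j_*+n\sum_{i\le j_*}\gamma i\,\xi_i\,(j_*/i)^{2/3}\lesssim n\gamma^2j_*=o(D^{4/5}).$$
Here we used $j_*\lesssim\sqrt{\log L}\lesssim D^{3/4}$. By Lemma 4.4, $n|\mathbb E\mathcal R^{(m)}|/M$ is bounded by the right side of (4.1). With $m=0$, this proves (4.1).

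For (4.2), repeat the proof of Lemma 4.6 for $c=\emptyset$, using the direct flow from $p_0^+$ to $g_\ell$. Its energy is $O(\log L)$, so Lemma 4.4 gives the claim.

**Step 2.** For (4.3), take $S=1$ and form the alternating sum of the first relations in (4.11). Most horizontal terms cancel, and we get
$$\sum_{m=1}^n(-1)^{m-1}\mathcal R^{(m)}\approx D_*H_\emptyset-\kappa\sum_{c\ne\emptyset}(-1)^{|c|}V_c-d\sum_{|c|<n}(-1)^{|c|}H_c-(-1)^n\sum_{|c|=n}D_{i(c)}H_c .$$
The left side was bounded in Step 1. The last two sums obey the same bound by Lemma 4.4, since $\prod_j(1+\xi_j)\lesssim\gamma j_*$.

The vertical sum is $\kappa\sum_xG_x\psi_x\nabla_2\sigma_x$. Here $\psi_x$ is local, has size $K$, and does not involve the endpoints of the bond. By Lemma 4.2, orthogonality and (4.7),
$$\tfrac\kappa2\,\mathbb E[\psi_x^2(\nabla_2\sigma_x)^2]=\kappa\|\psi_x\|_{L^2(\nu_0)}^2+\mathfrak n\le(1+o(1))D .$$
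Now (2.4) gives (4.3). ∎

## 5. Improving the dissipation bound: Proof of Proposition 3.1

Assume that (3.1) holds for some $\alpha\in(3,36]$. We show that it then holds for $\alpha'=3+\frac{11}{12}(\alpha-3)$. In view of Lemma 3.3, finitely many iterations prove the proposition.

Let $R=L/D^{\alpha/4}$ and $\bar u=D^{\alpha/3}/L\ge1/R$. Our assumption reads
$$\operatorname{Av}\iota\lesssim R^{-4},\qquad\operatorname{Av}\mathbb E|b|^3\lesssim\bar u^3 .$$
In this section, $G$ is as in Proposition 4.1 and satisfies $|\nabla G|\lesssim1/L$. We split the proof into five steps.

**Step 1.** We claim that
$$\operatorname{Av}\big(\|Z\|^2+\|\tilde Z\|^2\big)\lesssim\bar u^2,\qquad\operatorname{Av}\|\tilde Z-Z\|^2\lesssim R^{-2},\qquad\operatorname{Av}\|b_x-\tilde Z_{x-\mathsf e_1}\|^2\lesssim R^{-2}.\tag{5.1}$$
The first bound follows from $\sigma=\beta+(\sigma-\beta)$ and the orthogonality of the martingale differences.

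Next, let $P$ be the difference of two such block averages within distance $O(R)$ of $x$. By Lemma 2.1, $P=\sum_ef(e)\nabla_e\sigma$ with $|f|\lesssim1/R$. The kernel of $P$ has gradient $O(R^{-3})$. Separating the two spins of $e$ from the rest of $P$, (2.3) gives
$$|\mathbb E[P\nabla_e\sigma]|\lesssim\sqrt{\iota_j}\,(\|P\|+R^{-2})+R^{-3}$$
for $e$ in column $j$. Multiplying by $f(e)$ and summing, we get $\|P\|\lesssim\sum_{|j-k|\lesssim R}\sqrt{\iota_j}+1/R$. This proves the second bound. The third follows from this estimate and Lemma 2.3(i), since $\tilde Z_{x-\mathsf e_1}$ is $\mathcal G_x$-measurable.

**Step 2.** We claim that
$$\operatorname{Av}\mathbb E[\sigma_xZ_x^\ell-\beta_x^2]\lesssim\frac{D^{2/5}}{R^2}+\frac{\bar u}R,\qquad\operatorname{Av}\mathbb E\big[\tilde Z_x(\sigma_xZ_x^\ell-\beta_x^2)\big]\lesssim\bar u\Big(\frac{D^{2/5}}{R^2}+\frac{\bar u}R\Big).\tag{5.2}$$
Note that $\tilde Z_x$ is $\mathcal F_x$-measurable, and use (2.8) with $X=Z^\ell_x$. The covariance is bounded by Lemma 2.3(iii), as $\log(R/\ell)\le D^{4/5}$.

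The other term in (2.8) is smaller. Indeed, Lemma 2.3(i) gives $\operatorname{Av}\|\mathbb E[Z_x^\ell-\sigma_x\mid\mathcal F_x]\|^2\lesssim\mathfrak nL^{-2}$. Moreover, by Lemma 3.2, $|\tilde Z_x|\le K/L$ outside an event of probability $L^{-10}$.

**Step 3.** We claim that
$$\Big|\sum_kG_k\,\mathbb E[(\tilde Z_x+Z_x)\nabla_1\sigma_x]\Big|\lesssim\bar u^2.\tag{5.3}$$
Indexing each pair of spins by its right site, we have $\sum_xG_x(\tilde Z_x+Z_x)\nabla_1\sigma_x=\sum_x\sigma_x(p_x\sigma)_x$, where
$$p_x(z)=(G_x-G_{x+z+\mathsf e_1})g_R(z)-(G_{x+\mathsf e_1}-G_{x+z})g_R(z-\mathsf e_1).$$
The bounds on $\nabla G$ and $\nabla g_R$ give $|p_x|\lesssim L^{-1}R^{-2}$. Now
$$\mathbb E[\sigma_x(p_x\sigma)_x]=\sum_zp_x(z)\,\mathbb E[\beta_xb_{x+z}]+\mathbb E\operatorname{Cov}(\sigma_x,(p_x\sigma)_x\mid\mathcal F_x),$$
and (5.3) follows from Lemma 2.3(ii).

**Step 4.** We now bound the error term in the entropy flux. By Lemma 2.3(iv) and (5.1), we may replace $\mathbb E[b_x\Xi_x]$ by
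$$-\lambda\,\mathbb E\big[\tilde Z_y(\sigma_y\sigma_{y-\mathsf e_1}-\beta_y^2)\big],\qquad y=x-\mathsf e_1,$$
at an average cost of $O(\sqrt{\log L}\,R^{-3}+\bar uR^{-2})$. By (5.2), we may then replace $\beta_y^2$ by $\sigma_yZ_y^\ell$.

Write $2\tilde Z=(\tilde Z+Z)+(\tilde Z-Z)$. To the first part we apply (4.1) and (5.3), and to the second part we apply (4.2). Using (5.1), we obtain
$$\frac1L\Big|\sum_kG_k\mathbb E[b_k\Xi_k]\Big|\lesssim\frac{D\bar u^2}L+\frac{D^{2/5}\bar u}{R^2}+\frac{D^{3/4}}{R^3}+\frac{\bar u^2}R\lesssim\frac{D^{\alpha'}}{L^3}.\tag{5.4}$$
Indeed, the four exponents of $D$ are $1+\frac{2\alpha}3$, $\frac25+\frac{5\alpha}6$, $\frac34+\frac{3\alpha}4$ and $\frac{11\alpha}{12}$, and each is at most $\alpha'$.

**Step 5.** We use Lemma 2.3(v) with $\theta=0$, $t=1/R$ and $r(s)=R^{1/4}s^{-3/4}$. Then $\int_t^2r(s)^2ds\lesssim R$. By the Azuma–Hoeffding inequality for $\sigma-\beta$,
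$$\mathbb E\big(\pm Z_x^{r(s)}-s/2\big)_+\le\sum_zg_{r(s)}(z)\,\mathbb E\big(|b_{x+z}|-s/4\big)_++Cs\,e^{-c\sqrt{sR}}.$$
The left side is the expectation of a monotone function. Hence we may apply this bound under any measure $\mu'$ that dominates $\mu$ (plus sign) or is dominated by $\mu$ (minus sign). Writing $b'$ for the conditional means under $\mu'$, we get
$$\operatorname{Av}\mathbb Eb_\pm^3\lesssim R^{-3}+x\qquad\text{whenever }\operatorname{Av}\mathbb E_{\mu'}|b'|^3\lesssim x.\tag{5.5}$$

Suppose first that $u_{N+1}=0$. Then $\mu$ dominates $\nu_0$, so $\operatorname{Av}\mathbb Eb_-^3\lesssim R^{-3}$. By Hölder's inequality, $\operatorname{Av}\mathbb E[b_-\mathsf v]\lesssim\bar u^2/R$. By Lemma 2.3(iv), $\operatorname{Av}\mathbb E\Xi^2\lesssim KL^{-4}$. Sum (2.9) with $\theta=0$ against a function $G\ge0$ that equals $1$ on the given window. Together with (5.4), this gives $\operatorname{Av}\mathbb E|b|^3\lesssim D^{\alpha'}L^{-3}$.

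For general reservoirs, $\mu$ lies between the systems with reservoirs $(0,u_{N+1})$ and $(u_0,0)$. The upper system was just treated, and so was the mirror image of the lower one. The tail bound for block averages above applies equally to reflected blocks. By (M3) and the argument for (5.5), the bound on $\mathbb E|b|^3$ therefore holds for $\mu$.

Finally, average (2.10) over $k$ and $k'$, with smooth weights on either side of the window and at distance at least $h$ from it. By (5.4), we get $\sum_W\iota\lesssim D^{\alpha'}L^{-3}$. ∎

## 6. Proofs of the main results

### 6.1. The limiting equation

Combine (2.1), (4.1) with $S=1$, and (5.2), taking $\alpha=3.1$. For every $G$ as in Proposition 4.1, we obtain
$$\sum_kG_k\Big(\delta+D_*(u_k-u_{k-1})+\lambda\mathbb E\beta_k^2\Big)=O(D^{1.95}/L).\tag{6.1}$$
We take either $L=N$ and $O=(0,1)$, or $L=o(N)$ and $O=(0,\infty)$. For $y\in O$, set
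$$U_L(y)=\frac{\lambda L}{D_*}u_{\lfloor yL\rfloor},\qquad m_L(y)=\Big(\frac{\lambda L}{D_*}\Big)^2\mathbb E\beta_{\lfloor yL\rfloor}^2\ge U_L(y)^2,\qquad\Delta_L=\frac{\lambda L^2\delta}{D_*^2}\ge0 .$$

**Lemma 6.1.** *Every sequence has a subsequence along which $\Delta_L\to\Delta$, $U_L\to U$ weakly in $L^2_{\rm loc}(O)$, and $m_L\to m$ vaguely as measures. The limits satisfy*
$$-U'=\Delta+m,\qquad m\ge U^2\,dy.\tag{6.2}$$
*Moreover, $\limsup U_L(y)\le U(y-)$, and $U_L\to U$ locally uniformly if $U$ is continuous.*

*Proof.* For $\varphi\in C_c^\infty(O)$, testing (6.1) with $\varphi^2$ gives
$$\int\varphi^2(\Delta_L+m_L)\le\tfrac12\int\varphi^2U_L^2+C_\varphi .$$
Since $m_L\ge U_L^2$, this gives compactness. Passing to the limit in (6.1) gives (6.2).

Next, take $G$ equal to $1$ on $[k,k']$ and decaying linearly over $L/(\log L)^5$ columns. By (2.3) and Proposition 3.1, $u$ varies by $o(1/L)$ over this many columns. Thus (6.1) gives $u_{k'}\le u_k+o(D/L)$, uniformly for $k<k'$ in a window. This approximate monotonicity and the weak convergence imply the remaining claims. ∎

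### 6.2. Proof of Theorems 1.1 and 1.3

Let $L=N$, and consider any limit from Lemma 6.1. It suffices to show that $\Delta=\omega^2$ and that $U$ is the profile in Theorem 1.3. We will also show that $m=U^2$.

**Step 1.** Assume $A,B<\infty$. Expanding (2.7) gives
$$I(0)=\frac{D^3}{\lambda^2N^3}\big(\mathcal I+o(1)\big),\qquad\mathcal I=\Delta(A+B)+\frac{A^3+B^3}3=\int_{-B}^A(\Delta+s^2)\,ds .$$
Let $\varphi\in C^1([0,1])$, and consider $\sum_{k=1}^{N+1}\varphi(\tfrac k{N+1})(u_k-u_{k-1})$. By (2.3), the columns within $O(N/(\log N)^2)$ of the reservoirs contribute $O(\sqrt{NI(0)}/\log N)=o(D/N)$.

On the other columns, use a dyadic partition of unity in the distance to the reservoirs. Apply (4.3) to each piece at its own scale $L'$, noting that $D(L')\sim D(N)$ and $\iota_j\le I_j^0$. By the Cauchy–Schwarz inequality, the absolute value of the sum is at most
$$(1+o(1))\|\varphi\|_{L^2}\sqrt{NI(0)/D}+o(D/N).$$
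By (M1), $U_L$ is uniformly bounded. Summing by parts and passing to the limit, we get
$$\Big|A\varphi(0)+B\varphi(1)+\int_0^1\varphi'U\Big|\le\sqrt{\mathcal I}\,\|\varphi\|_{L^2}.$$
Hence $U\in H^1(0,1)$, with $U(0)=A$, $U(1)=-B$ and $\int(U')^2\le\mathcal I$. On the other hand, (6.2) gives
$$\int(U')^2=\int(-U')(\Delta+U^2)+\int(-U')(m-U^2)=\mathcal I+\int(\Delta+m)(m-U^2).$$

It follows that $m=U^2$, and so $-U'=\Delta+U^2$. The function $U$ has a zero and is not identically zero, so $\Delta>0$. Solving the equation with the two boundary values gives $\Delta=\omega^2$ and the stated profile.

**Step 2.** For general $A,B$, replace $u_0$ by $\min(u_0,TD/(\lambda N))$ and $u_{N+1}$ by $\max(u_{N+1},-TD/(\lambda N))$. This can only decrease $\delta$. Applying Step 1 and letting $T\to\infty$, we find $\Delta\ge\omega^2$.

By (M1), we have $-B\le U\le A$. Thus the non-increasing function $\vartheta=\arctan(U/\omega)$ takes values in an interval of length $\omega$. By (6.2), almost everywhere,
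$$-\vartheta'=\omega\,\frac{\Delta+m_{\rm ac}}{\omega^2+U^2}\ge\omega,$$
where $m_{\rm ac}$ is the density of the absolutely continuous part of $m$. Equality must hold, and $\vartheta'$ has no singular part. Hence $\vartheta(y)=\arctan(A/\omega)-\omega y$, $\Delta=\omega^2$ and $m=U^2$. ∎

### 6.3. The boundary layer: Proof of Theorem 1.2

For the upper bound, apply Lemma 6.1 with $L=k$ and $O=(0,\infty)$. Suppose that $U(y)>0$. By (6.2), the function $1/U$ is positive and non-decreasing on $(0,y)$, with derivative at least $1$. Hence $U(y)\le1/y$, and $\limsup U_L(1)\le1$.

For the lower bound, fix $T>2$. By (M2), $\rho_k$ is at least the density in column $k$ of the system with $\lceil Tk\rceil$ columns and $\rho_{\rm R}=0$. Theorem 1.1 gives
$$\liminf\frac{(1-q)k}{D(k)}\Big(\rho_k-\frac12\Big)\ge\frac\pi T\cot\frac\pi T .$$
The right side tends to $1$ as $T\to\infty$. ∎

### 6.4. Product approximation: Proof of Theorem 1.4

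Since $m=U^2$ and $U_L\to U$ locally uniformly,
$$\sum_{\varepsilon N\le k\le(1-\varepsilon)N}\mathbb E(\beta_k-u_k)^2=o(D^2/N).$$
By the chain rule and Jensen's inequality, the relative entropy of $\mu|_{\mathcal B_N}$ with respect to the product of its marginals is at most $C\sum_{x\in\mathcal B_N}\mathbb E(\beta_x-u_{x_1})^2$. This entropy is the same for all vertical translates of $\mathcal B_N$. Averaging over the translates shows that it tends to zero. Pinsker's inequality gives (i).

For (ii), suppose first that $t<\infty$. By Theorem 1.1,
$$\sum_{x\in\mathcal B_N}u_{x_1}^2\to s^2:=\frac{t\pi^2}{\lambda^2}\int_\varepsilon^{1-\varepsilon}\cot^2(\pi y)\,dy .$$
Under $\nu_0$, the log-likelihood ratio $\sum_{x\in\mathcal B_N}\log(1+u_{x_1}\sigma_x)$ converges in law to $\mathcal N(-s^2/2,s^2)$. The total variation distance between the two product measures therefore tends to $\operatorname{erf}(s/\sqrt8)$, and (i) gives the claim. The case $t=\infty$ follows by passing to smaller bands. ∎

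## Appendix A. Estimates on polynomials

We use hypercontractivity in the following form [18, Theorem 9.21]: a polynomial $P$ of degree $m$ in independent uniform signs satisfies $\|P\|_p\le(p-1)^{m/2}\|P\|_2$ for $p\ge2$.

We also need that square-summing over some variables preserves tree bounds:
$$\Big(\sum_{y'}T(v,y,y')^2\Big)^{1/2}\le K\,T(v,y),\tag{A.1}$$
where the sites of $y'$ range over a box of side $L$.

To see this, consider a vertex $z$ with neighbours $w_1,\dots,w_k$ in a tree. If $w_1$ is the neighbour closest to $z$, then $\langle z-w_i\rangle\ge\langle w_1-w_i\rangle/2$ for all $i$. We reattach the other neighbours to $w_1$ and use $\sum_z\langle z-w_1\rangle^{-2}\lesssim\log L$. There are at most $n+3$ such steps, each costing at most $C^n\log L$, and at most $K$ trees.

*Proof of Lemma 4.2.* Take the coupling of Lemma 3.2 on the box, and add $\zeta\sim\nu_0$ with $\zeta\ge\zeta^-$. On the event of that lemma,
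$$|\sigma-\zeta|\le\mathsf m:=(\zeta^+-\zeta^-)+(\zeta-\zeta^-).$$
By Hoeffding's inequality for each of the three product measures, the sum of $\mathsf m$ over every square of side $r$ in the box is at most $3\theta r^2+r(\log L)^2\le Kr$, outside an event of probability $e^{-(\log L)^2}$. In that case,
$$\sup_z\sum_y\mathsf m_y\langle y-z\rangle^{-1}\le K.\tag{A.2}$$

Expand $P(\sigma)$ using $\sigma=\zeta+(\sigma-\zeta)$. The coefficient of $\prod_i(\sigma-\zeta)_{y_i}$ is a polynomial in $\zeta$. By (A.1), its $L^2$ norm is at most $KT(v,y)$. Apply hypercontractivity with $p=(\log L)^3$ and take a union bound over the $L^{O(n)}$ coefficients. Outside an event of probability $e^{-(\log L)^2}$, every coefficient is at most $KT(v,y)$ in absolute value. Since $|P|\le L^{O(n)}$ always, the exceptional events can be ignored.

We now sum over $y$ by removing leaves of the tree, using (A.2). This gives $|P(\sigma)|\le K$.

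For $P(\sigma)-P(\zeta)$, at least one variable is present, and we stop when only one edge at $v$ remains. If $P$ is local, we get
$$|P(\sigma)-P(\zeta)|\le K\sum_{|y-v|\le K\ell}\mathsf m_y\langle y-v\rangle^{-1}.$$
The right side is at most $K$, and its mean is at most $K\theta\ell=\mathfrak n$. Hence its fourth moment is negligible. ∎

*Proof of Lemma 4.3.* Let $P$ have degree $m$ and kernel $p$. By splitting the kernel, we may assume that $|p|$ is bounded by $\mathfrak n$ times the weight of one tree with one marked edge. Removing the marked edge splits the indices into two sets. We translate all variables of the first set along the random path of Lemma 2.1 from $0$ to $z\sim g_r$, where $r=L/\log L$. We move one variable by one step at a time.

Sites may coincide during this motion. To a tuple $y$, we therefore associate a set $\Pi(y)$ of $m$ distinct sites: insert the points one after another, each taking the first free site at or to the right of its position. The set $\Pi(y)$ does not depend on the order of insertion, and each point is displaced by less than $m$.

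Suppose that $y$ and $y'$ differ by one step of one point. Inserting this point last shows that $\Pi(y)$ and $\Pi(y')$ differ by moving one site a distance of at most $2m$. This move can be carried out in at most $2m$ nearest-neighbour steps into free sites. Each step, across a bond $e$, changes the monomial by $\pm\nabla_e\sigma$ times a monomial not involving $e$.

We thus obtain $P=\sum_e{:}\nabla_e\sigma\,\psi_e{:}+P_1$, where $P_1$ collects the final monomials. Displacements of size $O(m)$ change tree weights and multiplicities by at most a factor $K$. The path visits $w$ with probability $O(\langle w\rangle^{-1})$, and
$$\sum_{|w|\le L}\langle w\rangle^{-1}\langle x-w\rangle^{-2}\lesssim\langle x\rangle^{-1}\log L .$$
So the marked edge becomes an ordinary edge, and $\psi_e$ has negligible size at $e$. By (4.4), $P\approx P_1$.

In $P_1$, the weight of the marked edge is replaced by $\sum_zg_r(z)\langle x-z\rangle^{-2}\le KL^{-2}$. Distribute each monomial uniformly over the roots $v$ within distance $r$ of one of its sites. This gives a further factor $KL^{-2}$, which pays for joining $v$ to both components of the tree. Hence $P_1=\sum_vP_v$, where $P_v$ has size $\mathfrak nL^{-2}$ at $v$. There are $O(LM)$ roots, so Lemma 4.2 gives $P_1\approx0$. ∎

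*Proof of Lemma 4.4.* We may delete from $\varphi$ the monomials involving an endpoint of $e$, since this does not increase its norm. By (2.3), it suffices to bound the $L^2(\mu)$ norm of the factor multiplying $\nabla_e\sigma$.

If $S\neq1$, this factor differs from $S_v\varphi$ by the terms in which the variable of $S_v$ meets $e$ or a variable of $\varphi$. The kernel of $S_v$ is at most $K/L$, and there are at most $K\ell^2$ such sites. By the Cauchy–Schwarz inequality, (A.1) and Lemma 4.2, these terms have norm at most $K\ell/L=\mathfrak n$.

It remains to show that
$$\mathbb E[S_v^2\varphi^2]=\|\varphi\|_{L^2(\nu_0)}^2\,\mathbb ES_v^2+\mathfrak n .$$
The measure $\mu$ is invariant under vertical translations. We average the left side over vertical translations by at most $e^{-\gamma/2}L$. Moving $v$ by such a distance, in any direction, changes $S_v$ by a polynomial of negligible size. By Lemma 4.2, we may therefore keep $S_v$ fixed and average only $\varphi^2$, and we have $\|S_v\|=\|S_j\|+\mathfrak n$.

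Again by Lemma 4.2, this average of $\varphi^2$ changes by $\mathfrak n$ in $L^2$ when $\sigma$ is replaced by $\zeta$. Under $\nu_0$, translates of $\varphi$ at distance more than $K\ell$ are independent, and their fourth moments are at most $K$. So the average is within $\mathfrak n$ of $\|\varphi\|^2_{L^2(\nu_0)}$ in $L^2$. Since $\|S_v\|_4\le K$, the claim follows. ∎

## References

1. S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
2. H. van Beijeren, R. Kutner and H. Spohn. Excess noise for driven diffusive systems. *Phys. Rev. Lett.* 54 (1985).
3. O. Benois, R. Esposito, R. Marra and M. Mourragui. Hydrodynamics of a driven lattice gas with open boundaries: the asymmetric simple exclusion. arXiv:math-ph/0202014.
4. G. Cannizzaro, Q. Moulard and F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.
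5. G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.
6. B. Derrida, M. R. Evans, V. Hakim and V. Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. *J. Phys. A* 26 (1993).
7. R. Esposito, R. Marra and H.-T. Yau. Diffusive limit of asymmetric simple exclusion. *Rev. Math. Phys.* 6 (1994).
8. J. Fritz. On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo–Papanicolaou–Varadhan. *Comm. Math. Phys.* 133 (1990).
9. R. Holley. Free energy in a Markovian model of a lattice spin system. *Comm. Math. Phys.* 23 (1971).
10. H. K. Janssen and K. Oerding. Renormalized field theory and particle density profile in driven diffusive systems with open boundaries. *Phys. Rev. E* 53 (1996); arXiv:cond-mat/9605175.
11. M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
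12. J. Krug. Boundary-induced phase transitions in driven diffusive systems. *Phys. Rev. Lett.* 67 (1991).
13. C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. *Comm. Math. Phys.* 244 (2004).
14. C. Landim and H.-T. Yau. Fluctuation-dissipation equation of asymmetric simple exclusion processes. *Probab. Theory Related Fields* 108 (1997).
15. T. M. Liggett. Ergodic theorems for the asymmetric simple exclusion process. *Trans. Amer. Math. Soc.* 213 (1975).
16. T. M. Liggett. *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes.* Springer, 1999.
17. Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
18. R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
19. T. Sasamoto. Density profile of the one-dimensional partially asymmetric simple exclusion process with open boundaries. *J. Phys. Soc. Jpn.* 69 (2000).
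20. D. Schmid and Z. Yang. Sharp approximations for the stationary measures of the open ASEP I: The shock region. arXiv:2610.37639.
21. D. Schmid and Z. Yang. Sharp approximations for the stationary measures of the open ASEP III: The fan region. arXiv:2610.37620.
22. H.-T. Yau. $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. *Ann. of Math.* 159 (2004).
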